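# Variance Reduction for Quantum Semidefinite Programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a quantum algorithm that solves semidefinite programs with $m$ constraints on $s$-sparse $n\times n$ matrices using $\tilde O(s(\sqrt m\,\gamma^2+\sqrt n\,\gamma^3))$ queries, where $\gamma$ is the scale-invariant inverse precision. This improves both terms of the bound of van Apeldoorn and Gilyén by a factor of $\gamma^2$. In the block-encoding model we show that the first term is optimal. This determines the query complexity of finding a solution, up to logarithmic factors, whenever $\gamma^2\le n\le m/\gamma^2$.

The algorithm applies the "sampling from the sum" estimator of Carmon, Jin, Sidford and Tian at all time scales at once. We implement it with a data structure that reuses one pool of Gibbs states throughout the computation.

## 1 Introduction

We study semidefinite programs (SDPs)
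$$\mathrm{OPT}=\max\{\operatorname{tr}(CX): X\succeq0,\ \operatorname{tr}(A_jX)\le b_j\text{ for all }j\in[m]\},\tag{1}$$
where $C$ and the $A_j$ are $n\times n$ Hermitian matrices of norm at most 1. Such programs arise throughout combinatorial optimization and quantum information. Let $R$ bound the trace of $X$, let $r$ bound the $\ell_1$ norm of an optimal dual solution, and let $\epsilon$ be the desired additive error. The precision enters runtime bounds through $\gamma=Rr/\epsilon$.

Brandão and Svore [BS17] showed that quantum computers can solve (1) in time sublinear in the input size. Later work reached the optimal dimension dependence $\sqrt m+\sqrt n$, but the dependence on $\gamma$ remained open. The best upper bound we know of scales as $\sqrt m\gamma^4+\sqrt n\gamma^5$, while the accompanying lower bound scales as $\sqrt m\gamma$ [AG19a].

### 1.1 Our results

Table 1 compares our guarantee with earlier ones. Throughout, $\tilde O$ hides polylogarithmic factors in the problem parameters.

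| Method | Queries, up to logarithmic factors |
|---|---|
| [BS17] | $s^2\sqrt{mn}\,\mathrm{poly}(\gamma)$ |
| [AGGW20] | $s^2\sqrt{mn}\,\gamma^8$ |
| [BKL+19] | $s^2(\sqrt m\,\gamma^{10}+\sqrt n\,\gamma^{12})$ |
| [AG19a] | $s(\sqrt m\,\gamma^4+\sqrt n\,\gamma^5)$ |
| **Theorem 1** | $s(\sqrt m\,\gamma^2+\sqrt n\,\gamma^3)$ |

*Table 1: Quantum SDP solvers for matrices with at most $s$ nonzeros per row.*

**A faster solver.** Theorem 1 holds for general block-encoded input, with the normalization $\alpha$ in place of $s$. The algorithm returns a sparse feasible dual solution and a succinct description of a primal solution. It prepares $\tilde O(\gamma^2)$ Gibbs states, compared with $\tilde O(\gamma^4)$ in [AG19a].

**Optimality of the first term.** Theorem 2 shows that finding a solution requires $\tilde\Omega(\alpha\sqrt m\gamma^2)$ block-encoding queries when $m,n\ge\gamma^2$. Theorem 1 is therefore tight for $\gamma^2\le n\le m/\gamma^2$. We do not determine whether the term $\sqrt n\gamma^3$ is optimal, or whether estimating OPT alone is easier.

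**Gate complexity.** Given random access to qubits, the gate count matches the query count. If random access is available only to classical data, as in [AG19a], we need $\tilde O(\sqrt m\gamma^4+\gamma^5)$ further gates. This is still within the bound of [AG19a].

### 1.2 Our approach

We write (1) as a game between a player holding a Gibbs state $\rho_t$ and a player holding weights $y_t$ on the constraints, and run it for $T\approx\gamma$ iterations. The vector $y_t$ is too long to write down, so we build the Hamiltonian of $\rho_t$ from samples. Drawing $k$ samples takes about $T\sqrt{mk}$ queries. A standard optimistic method needs $T$ samples per iteration, for a total of $\sqrt mT^{2.5}$ queries.

**Sampling scheme design.** Carmon et al. [CJST20] estimate a difference $y-y'$ by sampling coordinates from a mixture of $y$ and $y'$, and they bound the variance by the KL divergence between the two. This suits quantum search, which can locate the large coordinates of $y+y'$ from crude estimates.

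We nest this estimator. The reference point at scale $d$ changes every $d$ iterations, and we compare it with the reference point at scale $2d$ using about $d^2$ samples. Each scale then costs $\sqrt mT^2$ queries.

The regret analysis must now absorb divergences between iterates at every distance, whereas the usual analysis absorbs only those between consecutive iterates. We obtain the missing terms by discounting a payoff of age $u$ by roughly $u^{-1/\log T}$.

**Data structure design.** Testing a coordinate of $y_t$ inside a search requires about $T^2$ copies of earlier Gibbs states. Previous solvers discard their copies after finding one constraint. We keep all copies in a single pure state, the *pool*, and use two facts:

1. Grover search reflects about the whole pool using only $\tilde O(T)$ state preparations.
2. With $\tilde O(\sqrt k)$ such reflections, we can learn the outcomes of $k$ searches and leave the pool intact.

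Each scale therefore costs $\tilde O(T^2)$ preparations.

### 1.3 Related work

**Matrix games.** For diagonal matrices, which correspond to zero-sum games, quantum algorithms achieve $\tilde O(\sqrt{m+n}\,\gamma^3)$ [AG19b] and $\tilde O(\sqrt{m+n}\,\gamma^{2.5}+\gamma^3)$ [BGJST23, GJLW23]. A lower bound of $\Omega(\sqrt{(m+n)\gamma})$ is reported in [Sen26]. These algorithms reuse classical samples freely, which is not possible with samples of noncommuting Gibbs states. A classical sublinear-time solver for sparse SDPs appears in [BDGV26].

**Variance reduction.** Besides sampling from the sum, we borrow from [CJST20] the use of Taylor series to handle exponential weights, and amortization over powers of two. Nested reference points appear in multilevel Monte Carlo [Gil08] and in [ZXG18]. Our update uses optimism [RS13], and its discount factors are the standard weights of discrete fractional integration [Lub86].

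**Quantum estimation.** Estimating $k$ expectations with about $\sqrt k$ state preparations is due to Huggins et al. [HWM+22]. Our Lemma 4 adapts the block-encoding version in [ACGN23]. Nondestructive and unbiased estimators of one expectation appear in [HW20, CH23]. The quantum OR lemma is from [HLM17, BKL+19], and sampling by searching over hashed thresholds is from [AW20].

### 1.4 Paper organization

Section 2 defines the problem, the access model and the data structure interface. Section 3 gives the optimization framework, and Section 4 applies it to SDPs. Section 5 implements the data structure, and Section 6 proves the lower bound. Appendix A contains the convergence proof.

## 2 Preliminaries

For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_1$ is the trace norm. For nonnegative vectors we write $H^2(p,p')=\sum_i(\sqrt{p_i}-\sqrt{p'_i})^2$.

An error is *negligible* if it can be made smaller than any fixed inverse polynomial in $mn\alpha\gamma$. The integer $\ell$ is a sufficiently large multiple of $\log(mn\alpha\gamma)$.

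The smoothness of Schatten norms [BCL94] gives, for martingale differences $\Gamma_i$ of dimension $n$,
$$\mathbb E\Big\|\sum_i\Gamma_i\Big\|^2\le O(\log 2n)\sum_i\mathbb E\|\Gamma_i\|^2.\tag{2}$$

### 2.1 The problem and optimality criterion

We assume $A_1=I$, $b_1=R$, $|b_j|\le R$, $R,r\ge1$ and $\epsilon\le1/4$. We also assume that the dual
$$\min\Big\{b^\top\lambda:\lambda\ge0,\ \sum_j\lambda_jA_j\succeq C\Big\}$$
attains OPT at a point of $\ell_1$ norm at most $r$.

An *$\epsilon$-solution* consists of a feasible $\lambda$ with $b^\top\lambda\le\mathrm{OPT}+\epsilon$, together with a description of some $X\succeq0$ satisfying $\operatorname{tr}(CX)\ge\mathrm{OPT}-\epsilon$ and $\operatorname{tr}(A_jX)\le b_j+\epsilon/r$ for all $j$.

We add one dimension, continue to call the dimension $n$, and set
$$B_0=-\tfrac1{8r}(C\oplus0),\qquad B_j=\tfrac14\big(A_j\oplus0-\tfrac{b_j}RI\big),\qquad\mathcal B(y)=\sum_{j\in[m]}y_jB_j.$$
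For a density matrix $\rho$ and any $y\ge0$, let $f(\rho,y)=\operatorname{tr}((B_0+\mathcal B(y))\rho)$ and
$$\mathrm{Gap}(\rho,y)=\max_{y'\ge0,\ \|y'\|_1\le1}f(\rho,y')-\min_{\rho'}f(\rho',y).$$

**Lemma 1.** *We always have $\mathrm{Gap}(\rho,y)\ge0$. Suppose $\mathrm{Gap}(\rho,y)\le1/(16\gamma)$. Let $X$ be $R$ times the top left block of $\rho$, let $\lambda=2ry$, and let $\Lambda=\max\{0,\lambda_{\max}(C-\sum_j\lambda_jA_j)\}$. Then $(X,\lambda+\hat\Lambda e_1)$ is an $\epsilon$-solution for every $\hat\Lambda\in[\Lambda,\Lambda+\epsilon/(2R)]$.*

*Proof.* Let $\upsilon=\max\{0,\max_j(\operatorname{tr}(A_jX)-b_j)\}$. Substituting the definitions gives
$$8Rr\,\mathrm{Gap}(\rho,y)=[b^\top\lambda+R\Lambda-\mathrm{OPT}]+[\mathrm{OPT}-\operatorname{tr}(CX)+2r\upsilon].$$
The first bracket is nonnegative because $\lambda+\Lambda e_1$ is feasible. The optimal dual solution gives $\operatorname{tr}(CX)\le\mathrm{OPT}+r\upsilon$, so the second bracket is at least $r\upsilon$. Under the hypothesis both brackets are at most $\epsilon/2$, and the claims follow. ∎

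### 2.2 Matrix access model

A *block-encoding* of $O$ is a unitary $U$ with $(\langle0|\otimes I)U(|0\rangle\otimes I)=O$. A query reads $b_j$, or applies a block-encoding of $A_j/\alpha$ or $C/\alpha$, or applies its inverse. Queries may be controlled, and $j$ may be in superposition. The usual sparse-matrix oracles provide this access with $\alpha=s$ [GSLW19].

We use the following results, each up to negligible error. As usual, we do not charge for precomputing their rotation angles.

**Fact 1** ([GSLW19]). *Let $O$ and the $O_i$ be Hermitian.*

- *(a) One use of a block-encoding of $O_i$, controlled on $i$, gives a block-encoding of $\sum_ia_iO_i/\|a\|_1$ for a stored vector $a$.*
- *(b) For $\Lambda>0$, $\tilde O(1+a/\Lambda)$ uses of a block-encoding of $O/a$ give a block-encoding of $\varphi(O)$. Here $\varphi$ is real, $|\varphi|\le1$, and $\varphi(x)=x/(2\Lambda)$ for $|x|\le\Lambda$.*
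- *(c) $\tilde O(1+\Lambda)$ uses of a block-encoding $U$ of $O$ implement $e^{\mathrm i\Lambda O}$. The circuit acts on the ancillas of $U$ only through controlled $U^{\pm1}$ and $\tilde O(1+\Lambda)$ controlled reflections about $|0\rangle$, and it returns them to $|0\rangle$.*

By (a) and (b), $\tilde O(\alpha)$ queries give a block-encoding of $B_j$. Through Section 5 we count that as one query, restoring the factor $\alpha$ in Theorem 1.

**Fact 2** ([AGGW20, AG19a, GSLW19]). *Let $E$ be a stored linear combination of block-encoded $n\times n$ Hermitian matrices, whose coefficients have $\ell_1$ norm at most $\beta\ge1$. With $\tilde O(\beta\sqrt n)$ queries one can estimate $\lambda_{\max}(E)$ to within $1/2$. Given this estimate, a unitary circuit with $\tilde O(\beta\sqrt n)$ queries prepares a purification of $e^E/\operatorname{tr}e^E$.*

The circuit depends on $E$ only through stored data, so it can run on a superposition of stored Hamiltonians. We call one use of it, or of its inverse, a *preparation*.

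**Fact 3** (Fast OR lemma [BKL+19]). *For projectors $\Pi_1,\dots,\Pi_k$, there is a circuit with $O(\sqrt k)$ uses of $\sum_j|j\rangle\langle j|\otimes(I-2\Pi_j)$ that behaves as follows on one copy of a state. It accepts with probability at least $1/5$ if some $\langle\Pi_j\rangle\ge0.99$. It accepts with probability at most $1/10$ if $\sum_j\langle\Pi_j\rangle\le0.01$.*

### 2.3 Data structure interface

The data structure `StatePool` receives Gibbs states $\rho_0,\rho_1,\dots,\rho_{T-1}$ one at a time. It provides access to vectors $y_t$ of the form
$$\log[y_t]_j=c_t+\sum_{t'=0}^{t-1}[w_t]_{t'}\operatorname{tr}(B_j\rho_{t'}),$$
where $c_t$ and $w_t$ are known, and $y_t=y_0$ for $t<0$. Let $G_t=\rho_0+\dots+\rho_{t-1}$. We require two properties.

- **(W1)** The sum above is a linear combination of the numbers $\operatorname{tr}(B_jG_{t'})$, $t'\le t$, with total absolute weight at most 1. These combinations can be evaluated for all $t$ with $\tilde O(T)$ gates.
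- **(W2)** $\|w_t-w_{t-1}\|_1\le1$.

A *weight vector* is indexed by *items* $i$, each belonging to a constraint $j(i)$. There are two kinds:

- A *window* is the entrywise geometric mean of $y_t$ over an interval of times. Its items are $[m]$.
- The *history* has entry $[y_t]_j/T$ at item $(j,t)\in[m]\times[T]$.

In the table below, $q$ is a weight vector or a sum of two windows, and $h$ is an efficiently computable function on items. An item is *heavy* if $h(i)<\theta q_i$ and *light* if $h(i)\ge e\theta q_i$.

In `Estimate`, $J$ is a list of items with accuracies $\sigma_i\in(0,1]$. The vector $x$ is either a weight vector, in which case $\beta=T$, or the entrywise ratio of two windows contained in $\beta$ consecutive times.

| Function | Guarantee | Queries | Preparations |
|---|---|---|---|
| `Add`$(\rho_t)$ | Stores $\rho_t$ | none | $\tilde O(T)$ |
| `Detect`$(q,h,\theta)$ | Says yes if some item is heavy, and no if all are light | $\tilde O(T\sqrt m)$ | $\tilde O(T)$ |
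| `List`$(q,h,\theta,K)$ | If at most $K$ items are not light, lists all heavy items and no light ones | $\tilde O(T\sqrt{mK}+TK)$ | $\tilde O(T\sqrt K)$ |
| `Estimate`$(x,J,\sigma)$ | Returns independent $Z_i\in(1\pm\sigma_i)x_i$ with $\mathbb EZ_i=x_i$, for $i\in J$ | $\tilde O(\beta\sum_i\sigma_i^{-1})$ | $\tilde O(\beta(\sum_i\sigma_i^{-2})^{1/2})$ |

The query column excludes queries made inside preparations. The law of $Z_i$ does not depend on the other members of $J$. Section 5 implements this interface with negligible error in total variation.

## 3 Framework

Let $T=2^L$ with $L\ge2$. The following definition adapts the centered-local estimators of [CJST20].

**Definition 1.** For $p,p'\ge0$ and $1\le d\le T$, a random vector $v$ is a *$d$-centered estimator* of $(p,p')$ if, conditionally on the past,
$$\mathbb Ev=p-p'\qquad\text{and}\qquad\mathbb E\|\mathcal B(v-\mathbb Ev)\|^2\le\frac{H^2(p,p')+d/T}{d^2}.$$

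A *block* is a dyadic subinterval $I$ of $\{1,\dots,T\}$. Let $I^\uparrow$ be its parent, and let $I^-$ be the $|I|$ integers immediately before it. The *reference point* $y_I$ is the geometric mean of $y_t$ over $t\in I^-$. For the root block we set $y_{I^\uparrow}=0$.

The discount factors are $\kappa_0=1$ and $\kappa_u=(1-\frac1{Lu})\kappa_{u-1}$.

**Algorithm 1 (discounted optimistic multiplicative weights).** Set $\rho_t=I/n$ and $y_t=\mathbf 1/m$ for $t\le0$. For $t=1,\dots,T$:

1. For each block $I$ starting at $t$, draw an $|I|$-centered estimator $v_I$ of $(y_I,y_{I^\uparrow})$. Also draw a 1-centered estimator $v'_t$ of $(y_{t-1},y_{t-2})$. Set $\tilde y_t=v'_t+\sum_{I\ni t}v_I$.
2. Let $\rho_t$ be the density matrix proportional to $\exp\big(-\eta\sum_{t'=1}^t\kappa_{t-t'}(B_0+\mathcal B(\tilde y_{t'}))\big)$.
3. Let
$$[y_t]_j=\frac1m\exp\Big(\sum_{t'=1}^t\kappa_{t-t'}\big[\eta\operatorname{tr}(B_j(2\rho_{t'-1}-\rho_{t'-2}))-\vartheta_{t'}\big]\Big).$$
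Here $\vartheta_t\ge0$ is any number for which $\|y_t\|_1\le120$, and for which $\|y_t\|_1\ge1$ if $\vartheta_t>0$.

Return $\bar\rho=\frac1T\sum_{t=1}^T\rho_t$ and $\bar y=\frac1T\sum_{t=1}^Ty_t$.

Since $y_{\{t\}}=y_{t-1}$, the differences estimated in $\tilde y_t$ telescope to $2y_{t-1}-y_{t-2}$. The slack in step 3 spares us from computing a normalization constant accurately.

**Proposition 1.** *For a sufficiently small constant $c$ and $\eta=c/L\le1/8$, Algorithm 1 satisfies $\mathbb E\,\mathrm{Gap}(\bar\rho,\bar y)=O(L\log(mn)/T)$.*

The proof is in Appendix A.

## 4 Semidefinite programs

In Sections 4.1 and 4.2 we treat the interface of Section 2.3 as exact.

### 4.1 Gradient estimator

Let $p,p'$ be two windows contained in $3d$ consecutive times, or let $p$ be any weight vector and $p'=0$. By the AM–GM inequality, both have mass at most 120. Put
$$q=p+p',\qquad\Delta=p-p',\qquad\nu=\sqrt{d/T},\qquad k=\Theta(\ell^2d^2).$$

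Fix a prime $P=\Theta(mT)$ with $P\ge20mT$. A *random hash* $h$ is a uniformly random polynomial of degree less than $2\ell$ over $\mathbb F_P$, with its values divided by $P$. These values are $2\ell$-wise independent, and
$$\min\{1,x\}\le\Pr[h(i)<x]\le x+1/P\quad\text{for }x\ge0.$$

We sample from the sum $q$ as follows.

1. Draw $h$ and call `List`$(q,h,3k,K)$, with $K=O(k)$ as specified in the proof of Lemma 3.
2. For the listed items, call `Estimate` on $p$ and $p'$ with accuracy $1/2$. Doubling the sum of the results gives $\hat q_i\in[q_i,3q_i]$.
3. Keep item $i$ if $h(i)<k\hat q_i$. Set $\pi_i=\min\{1,\lceil Pk\hat q_i\rceil/P\}$ and $\sigma_i=\min\{1,(k\hat q_i)^{-1/2}\}$.
4. For the kept items, obtain estimates $Z_i$ of $p_i$ with accuracy $\sigma_i$, and $Z'_i$ of $p'_i/p_i$ with accuracy $\nu\sigma_i$. If $p'=0$, set $Z'_i=0$.
5. Let $Y_i=Z_i(1-Z'_i)$ and return $v=\sum_{i\text{ kept}}(Y_i/\pi_i)e_{j(i)}$.

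The analysis uses a moment bound for limited independence.

**Lemma 2.** *Let $X_i$ be $2\ell$-wise independent real random variables of mean zero, with $|X_i|\le\sqrt W$ and $\sum_i\mathbb EX_i^2\le W$. For Hermitian $O_i$ of dimension $n$ and norm at most 1,*
$$\mathbb E\Big\|\sum_iX_iO_i\Big\|^{2\ell}\le n(2\ell)^{2\ell}W^\ell.$$

*Proof.* Expand $\mathbb E\operatorname{tr}(\sum_iX_iO_i)^{2\ell}$ and group the terms by which positions carry equal indices. There are at most $(2\ell)^{2\ell}$ such partitions, and those with a singleton contribute zero. Every other partition contributes at most $nW^\ell$, because $\sum_i\mathbb E|X_i|^a\le W^{a/2}$ for $a\ge2$. ∎

**Lemma 3.** *The vector $v$ has mean $\sum_i\Delta_ie_{j(i)}$ and satisfies the variance bound of Definition 1. It is nonnegative if $p'=0$. Except with negligible probability, it has $\tilde O(d^2)$ nonzeros and $\ell_1$ norm $O(1)$, and computing it takes $\tilde O(Td\sqrt m+Td^2)$ queries and $\tilde O(Td)$ preparations.*

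For the mean and variance we take the list to be complete. The proof shows that the size condition of `List` fails only with negligible probability.

*Proof.* **Mean.** Imagine drawing $\hat q_i$ and $Y_i$ for every item before drawing $h$. Since $\hat q_i\le3q_i$, every item with $h(i)<k\hat q_i$ is listed, so this does not change the law of $v$.

Condition on $\hat q$, and let $\chi_i$ indicate the event $h(i)<k\hat q_i$. Then $\mathbb E\chi_i=\pi_i$ and $\mathbb EY_i=\Delta_i$, and the $Y_i$ are independent of each other and of $h$. This gives the claimed mean.

**Variance.** As in [CJST20], the key is that the sum controls the difference:
$$\sum_i\frac{\Delta_i^2}{q_i}\le2H^2(p,p').\tag{3}$$
This holds because $(\sqrt{p_i}+\sqrt{p'_i})^2\le2q_i$. Now write
$$\mathcal B(v-\mathbb Ev)=\sum_i\chi_i\frac{Y_i-\Delta_i}{\pi_i}B_{j(i)}+\sum_{i:\,\pi_i<1}(\chi_i-\pi_i)\frac{\Delta_i}{\pi_i}B_{j(i)}.$$

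For the first sum, note that $|Y_i-\Delta_i|\le\sigma_i(|\Delta_i|+2\nu q_i)$ and $\sigma_i^2/\pi_i\le1/(kq_i)$. Applying (2) conditionally on $h$, and then (3), bounds its second moment by $O(\ell/k)(H^2+\nu^2)$.

For the second sum, let $W=\sum_{\pi_i<1}\Delta_i^2/\pi_i$, which is at most $2H^2/k$ by (3). We split the items into two classes.

- Items with $|\Delta_i|/\pi_i\le\sqrt W$ contribute second moment $O(\ell^2W)$, by Lemma 2 and Jensen's inequality.
- The remaining items satisfy $\sum|\Delta_i|\le\sqrt W$. Their contribution has norm at most $\sum(\chi_i+\pi_i)|\Delta_i|/\pi_i$. This quantity has mean at most $2\sqrt W$ and variance at most $W$.

The total second moment is $O(\ell^2/k)(H^2+\nu^2)$, which meets Definition 1 for our choice of $k$.

**Cost.** The number of items that are not light has mean at most $W'=720ek+1$. By Lemma 2 in dimension one and Markov's inequality, it exceeds $K=\lceil W'+4\ell\sqrt{W'}\rceil=O(k)$ with probability at most $4^{-\ell}$.

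Otherwise the kept items satisfy $\sum\sigma_i^{-2}\le\sum(1+3kq_i)=O(k)$, and hence also $\sum\sigma_i^{-1}=O(k)$. The ratio estimate has $\beta/\nu=3\sqrt{dT}\le3T$. The stated costs now follow from the interface. Finally, $|Y_i|/\pi_i=O(q_i+1/k)$, so $\|v\|_1=O(1)$. ∎

### 4.2 Implementation details

**Data structure invariants.** We call `Add` on each $\rho_t$ as soon as it is defined. To check (W1), observe that
$$\sum_{t'=1}^t(2\rho_{t'-1}-\rho_{t'-2})=2G_t-G_{t-1}-G_1.$$
The $\kappa_u$ are positive and decreasing, so $\sum_{u\ge0}|\kappa_u-\kappa_{u-1}|\le2$, where $\kappa_{-1}=0$. Summation by parts then gives total weight at most $8\eta\le1$. The combinations are convolutions, which the fast Fourier transform evaluates with $\tilde O(T)$ gates.

The same bound on $\kappa$ gives $\|w_t-w_{t-1}\|_1\le6\eta$, which is (W2).

**Sampling.** For a block $I$ other than the root, $I^-$ and $(I^\uparrow)^-$ lie within $3|I|$ consecutive times. Lemma 3 therefore supplies every estimator in step 1.

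**Preparing Gibbs states.** By Lemma 3, the exponent in step 2 has coefficients of $\ell_1$ norm $\tilde O(T)$. Fact 2 then gives a preparation with $\tilde O(T\sqrt n)$ queries. The estimators have $\tilde O(T^2)$ nonzeros altogether, so storing all $T$ coefficient vectors takes $\tilde O(T^3)$ operations.

**Normalization.** To test the mass of a candidate $y$, draw $h$ and call `Detect`$(y,h,1/40)$.

- If $\|y\|_1\le e$, the answer is yes with probability at most $e^2/40+m/P<1/4$.
- If $\|y\|_1\ge120$, then either some item is heavy for every $h$, or the expected number of heavy items is at least 3. By the second moment method, the answer is yes with probability at least $3/4$.

A majority of $O(\ell)$ trials makes the error negligible. We try $\vartheta_t=0,1,2,\dots$ until the answer is no. The resulting mass is below 120. If $\vartheta_t>0$, the previous candidate had mass above $e$, so the resulting mass is above 1.

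Only $O(1)$ candidates are needed. Indeed, by (4) in Appendix A, the first candidate is at most $e^{3\eta}$ times a weighted geometric mean of earlier iterates, so its mass is at most $120e$.

**Averaging.** At the end we apply Lemma 3 to the history, with $p'=0$ and $d=T$. This gives a sparse $\hat y\ge0$ with $\mathbb E\|\mathcal B(\hat y-\bar y)\|=O(1/T)$.

### 4.3 Algorithm guarantee

**Theorem 1.** *There is a quantum algorithm that returns an $\epsilon$-solution of (1) with probability at least $2/3$, using*
$$\tilde O\big(\alpha(\sqrt m\,\gamma^2+\sqrt n\,\gamma^3)\big)$$
*queries. The dual solution has $\tilde O(\gamma^2)$ nonzeros. The primal solution is a scaled block of a mixture of $\tilde O(\gamma)$ Gibbs states, whose Hamiltonians involve $\tilde O(\gamma^2)$ input matrices.*

*Proof.* Consider the ideal run, in which every subroutine meets its specification exactly. Proposition 1 and the averaging step give
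$$\mathbb E\,\mathrm{Gap}(\bar\rho,\hat y)=O(L\log(mn)/T).$$
Choose $T=\tilde O(\gamma)$ so that this is at most $1/(160\gamma)$. The gap is nonnegative, so it is at most $1/(16\gamma)$ with probability at least $0.9$. Fact 2, after rescaling, finds the number $\hat\Lambda$ of Lemma 1 with $\tilde O(\gamma\sqrt n)$ queries. We then have an $\epsilon$-solution.

Over all uses of Lemma 3, we have $\sum d=O(LT)$ and $\sum d^2=O(T^2)$. Including normalization and `Add`, the algorithm makes $\tilde O(\sqrt mT^2+T^3)$ direct queries and $\tilde O(T^2)$ preparations. Each preparation takes $\tilde O(T\sqrt n)$ queries, which gives the stated bound.

The actual run has polynomially many steps, each with negligible error, so it differs from the ideal run by at most $0.01$ in total variation. We halt it if it exceeds its budget. ∎

With random access to memory, the circuits use $\tilde O(1)$ gates per query, in addition to $\tilde O(T^3)$ classical operations. Random access to qubits occurs $\tilde O(1)$ times per direct query or preparation, and it addresses $\tilde O(T^2)$ qubits. Replacing each such access by a scan gives the second gate bound of Section 1.1.

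## 5 Data structure implementation

Let $\psi_t$ be the pure state output by the preparation circuit for $\rho_t$.

### 5.1 Estimation

In the next two lemmas we hold one copy of a pure state $\Psi$ and can apply controlled reflections about it. We also have a block-encoding of Hermitian $O_i$, controlled on $i\in[k]$. We write $o_i=\langle\Psi|O_i|\Psi\rangle$. Both procedures have negligible error, and both return $\Psi$ intact.

**Lemma 4.** *Given $\tau_i\ge1$ and $\phi_i\in\mathbb R$, we can draw independent signs with means $\sin(\tau_io_i-\phi_i)$, using $\tilde O(\|\tau\|_2)$ reflections and $\tilde O(\|\tau\|_1)$ uses of the block-encoding.*

*Proof.* For $\xi\in\{\pm1\}^k$, let $O_\xi=\sum_i\xi_i\tau_iO_i$. The pool has dimension exponential in $T^2$, so matrix concentration bounds on $\|O_\xi\|$ are too weak. We instead bound the spectrum as seen from $\Psi$.

For uniform $\xi$, every monomial in $\xi$ has nonnegative mean, and every product of the $O_i$ has norm at most 1. Hence
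$$\mathbb E_\xi\langle\Psi|O_\xi^{2\ell}|\Psi\rangle\le\mathbb E_\xi\Big(\sum_i\xi_i\tau_i\Big)^{2\ell}\le(2\ell\|\tau\|_2^2)^\ell.$$
Set $\Lambda=2\sqrt{2\ell}\,\|\tau\|_2$. Let $\zeta_\xi$ be the weight of $\Psi$ on eigenvalues of $O_\xi$ outside $[-\Lambda,\Lambda]$. Markov's inequality gives $\mathbb E\zeta_\xi\le4^{-\ell}$.

By Fact 1(a,b), $\tilde O(1+\|\tau\|_1/\Lambda)$ uses give a unitary $U$ that, controlled on $\xi$, block-encodes $\varphi(O_\xi)$. The real number $a_\xi=\langle\Psi|\varphi(O_\xi)|\Psi\rangle$ satisfies
$$\Big|\Lambda a_\xi-\tfrac12\sum_i\xi_i\tau_io_i\Big|\le(\Lambda+\|\tau\|_1)\zeta_\xi.$$
The right side is negligible on average over $\xi$.

Now count the register of $\Psi$ among the ancillas of $U$, with $|\Psi\rangle|0\rangle$ playing the role of $|0\rangle$. Then $U$ is a block-encoding of $\operatorname{diag}(a_\xi)$ on the $\xi$ register. Fact 1(c) implements $|\xi\rangle\mapsto e^{\mathrm i\Lambda a_\xi}|\xi\rangle$ with $\tilde O(\Lambda)$ uses of $U$ and of reflections about $|\Psi\rangle|0\rangle$, and it restores that state.

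Apply this map to the uniform superposition over $\xi$. Up to negligible error, the result is the product state
$$\bigotimes_i\frac{e^{\mathrm i\tau_io_i/2}|{+1}\rangle+e^{-\mathrm i\tau_io_i/2}|{-1}\rangle}{\sqrt2}.$$
Measuring each qubit in a suitable equatorial basis gives the required signs. ∎

**Lemma 5.** *Given $\beta\ge1$ and $\sigma_i\in(0,1]$, we can draw independent $Z_i\in(1\pm\sigma_i)e^{\beta o_i}$ with mean $e^{\beta o_i}$, using $\tilde O(\beta(\sum_i\sigma_i^{-2})^{1/2})$ reflections and $\tilde O(\beta\sum_i\sigma_i^{-1})$ uses of the block-encoding. The law of $Z_i$ depends only on $o_i$, $\beta$ and $\sigma_i$.*

*Proof.* We describe the procedure for one index, writing $a=\beta o_i$ and $\sigma=\sigma_i$. It uses $\tilde O(1)$ signs, each with $1\le\tau_i=O(\beta/\sigma)$. Running all indices together through Lemma 4 gives the costs and the independence.

Suppose we know $\hat a$ with $|a-\hat a|\le\delta$. Then $O(\ell)$ signs of mean $\sin((a-\hat a)/\delta)$ let us halve $\delta$. Starting from $\hat a=0$ and $\delta=\beta$, we reach $|a-\hat a|\le\sigma/100$.

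Let $x=\sin((a-\hat a)/\sigma)$, so that $|x|\le0.01$. We have
$$e^{a-\hat a}=\exp(\sigma\arcsin x)=1+\sum_{u\ge1}c_ux^u,$$
where $c_u\ge0$ and $\sum_uc_u=e^{\sigma\pi/2}-1\le4\sigma$. Let $x_1,\dots,x_\ell$ be independent averages of $O(\ell)$ signs of mean $x$, and output
$$Z=e^{\hat a}\Big(1+\sum_{u=1}^\ell c_ux_1\cdots x_u\Big).$$

Except with negligible probability, every $|x_u|\le0.02$, and then $Z\in(1\pm\sigma/2)e^a$. Conditioned on this event, the mean of $Z$ is $(1+\sigma\zeta)e^a$ for a negligible $\zeta$. Mixing this law with a negligible point mass at one of $(1\pm\sigma)e^a$ makes the mean exactly $e^a$. So $Z$ is negligibly far in total variation from a variable with the stated properties. ∎

**`Estimate`.** We have $\log x_i=c+\sum_{t'}w_{t'}\operatorname{tr}(B_{j(i)}\rho_{t'})$ for known $c$ and $w$. Suppose $t$ states are stored. We apply Lemma 5 in one of two ways.

- For a weight vector, (W1) gives $\|w\|_\infty\le1$, where $w$ may depend on $i$. Take $\Psi=t^{-1/2}\sum_{t'<t}|t'\rangle\psi_{t'}$ and $O_i=\frac tT\operatorname{diag}(w)\otimes B_{j(i)}$.
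- For a ratio of windows, $w$ is common to all items, and (W2) gives $\|w\|_1\le\beta$. If $w=0$, the ratio is known. Otherwise take $\Psi\propto\sum_{t'}\sqrt{|w_{t'}|}\,|t'\rangle\psi_{t'}$ and $O_i=\frac{\|w\|_1}\beta\operatorname{diag}(\operatorname{sign}w)\otimes B_{j(i)}$.

In both cases $\beta o_i=\log x_i-c$. Creating $\Psi$ or reflecting about it takes $O(1)$ preparations.

### 5.2 The pool

**`Add`.** We append $N=\Theta(\ell L^2T)$ copies of $\psi_t$. The pool is thus the pure state $\Psi=\bigotimes_t\psi_t^{\otimes N}$.

**Lemma 6.** *A controlled reflection about the pool takes $\tilde O(T)$ preparations.*

*Proof.* For each of the at most $TN$ registers, consider the projector onto its intended state $\psi_t$. These projectors commute. Their joint eigenspaces are labelled by bit strings recording which registers are orthogonal to their intended states, and the eigenspace labelled zero is spanned by $\Psi$.

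Two preparations query one bit of the label: undo the preparation of that register, test for $|0\rangle$, and redo it. On each eigenspace, Grover search computes the OR of the label with $\tilde O(\sqrt{TN})=\tilde O(T)$ such queries and negligible error. We apply a phase according to the result and uncompute. ∎

**Lemma 7.** *Given $j$ and the pool, a circuit with $\tilde O(T)$ queries and no preparations estimates all the numbers $\log[y_t]_j$ defined so far to within $1/2$, except with negligible probability.*

*Proof.* Each $G_t$ is a sum of at most $L+1$ matrices of the form $\sum_{t'\in I}\rho_{t'-1}$, with $I$ a block. By (W1), it suffices to estimate each $\sum_{t'\in I}\operatorname{tr}(B_j\rho_{t'-1})$ to within $1/(2L+2)$.

Let $U_I$ be $1/N$ times the sum of the operators $B_j$ acting on the $N|I|$ corresponding registers. By Hoeffding's inequality, a measurement of $U_I$ on the pool is within $1/(4L+4)$ of the desired number, except with probability $2\exp(-N/(32(L+1)^2T))$.

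Fact 1(a) gives a block-encoding of $U_I/|I|$. Phase estimation of $U_I$ to within $1/(4L+4)$ therefore takes $\tilde O(|I|)$ queries. For fixed $j$ all the $U_I$ commute, so we can estimate them in succession and take a union bound. The total cost is $\sum_I\tilde O(|I|)=\tilde O(T)$. ∎

### 5.3 Search

Order the items by constraint, and consider a range of items that involves at most $m'$ constraints.

For each such constraint $j$, Lemma 7 gives estimates $\tilde q_i\in[e^{-1/2}q_i,e^{1/2}q_i]$ for all of its items. Accept $j$ if one of its items in the range has $h(i)<\sqrt e\,\theta\tilde q_i$. Run coherently, this test defines a projector $\Pi_j$ on the pool and the workspace.

Fact 3 turns these tests into a circuit $Q$ with $\tilde O(T\sqrt{m'})$ queries. It accepts with probability at least $1/5$ if the range contains a heavy item, and at most $1/10$ if all its items are light.

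We never measure the output of $Q$. Let $Z_{\rm out}$ be the Pauli $Z$ operator on its output qubit. Then $Q^\dagger Z_{\rm out}Q$ block-encodes an observable on the pool whose expectation determines the acceptance probability. After padding with tests that always reject, all ranges use the same circuit, with the range as an input.

Apply Lemma 5 to these observables, with $\beta=1$, a small constant accuracy, and the reflections of Lemma 6. This tests $O(K)$ ranges with $\tilde O(KT\sqrt{m'})$ queries and $\tilde O(T\sqrt K)$ preparations, and it returns the pool intact.

**`Detect`.** We test the single range containing all items.

**`List`.** We start with at most $K$ ranges, each involving at most $m'=\lceil m/K\rceil$ constraints. We test them, discard those that fail, halve the rest, and repeat until only tested single items remain.

A range containing a heavy item is never discarded. Every surviving range contains an item that is not light, so at most $K$ ranges survive each round. There are $O(\log(mT))$ rounds, which gives the stated costs.

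## 6 Lower bound

A description of $X$ may refer to input matrices, as ours does. To keep it from merely restating the problem, we allow it to refer to at most a small constant fraction of them.

**Theorem 2.** *There is a constant $c>0$ for which the following holds. Let $R=r=1$, $\alpha\ge1$, $m,n\ge\gamma^2$ and $m\ge1/c$. Suppose an algorithm returns an $\epsilon$-solution with probability at least $2/3$, and its description of $X$ refers to at most $cm$ constraint matrices. Then it makes $\tilde\Omega(\alpha\sqrt m\,\gamma^2)$ block-encoding queries on some input.*

*Proof.* **The instance.** Let $\delta=4\epsilon$, let $k$ be the largest power of two with $k\le\delta^{-2}$, and let $F$ be a $k\times k$ Hadamard matrix. For $g\in[k]$, let $S_g=\operatorname{diag}(F_{g,:},-F_{g,:})$, padded with zeros.

Form $k$ groups of $2w$ constraints each, where $w=\lfloor(m-1)/(2k)\rfloor$. In each group, half the constraints have side $\xi_j=1$ and half have side $\xi_j=-1$. A hidden bit string $z$ marks exactly one constraint in each group. Let $x_g$ be the side of the marked constraint in group $g$.

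Set $C=A_1=I$ and $b_1=1$. For $j$ in group $g$, set
$$A_j=\tfrac12\big((2z_j-1)\delta I-\xi_jS_g\big),\qquad b_j=0.$$
Any remaining constraints are zero.

The vector $a=\delta F^\top x/k$ satisfies $Fa=\delta x$ and $\|a\|_1\le\delta\sqrt k\le1$. Take $\operatorname{diag}(a_+,a_-)$ and spread the remaining trace equally over these $2k$ coordinates. The resulting matrix has trace 1 and $\operatorname{tr}(S_gX)=\delta x_g$, so it is feasible. Hence $\mathrm{OPT}=1$, and $e_1$ is an optimal dual solution.

In any $\epsilon$-solution, the marked constraint of group $g$ gives
$$x_g\operatorname{tr}(S_gX)\ge\delta(1-\epsilon)-2\epsilon>0.$$
So $X$ determines $x$.

**Query cost.** We use the adversary method [Amb02] to bound the cost of computing $\prod_gx_g$. Relate two inputs if one arises from the other by moving a mark to the opposite side of its group. Each input has $kw$ neighbors. At a position where two neighbors differ, the numbers of their neighbors that differ there are $w$ and 1. The bound is therefore $\Omega(kw/\sqrt w)=\Omega(\sqrt{mk})$ queries to $z$.

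We can block-encode $A_j/\alpha$ so that $z_j$ enters only through a rotation by an angle $O(\delta/\alpha)$. An algorithm with $Q$ block-encoding queries is then a fractional-query algorithm of cost $O(Q\delta/\alpha)$. For $t\ge2$, a fractional-query algorithm of cost at most $t$ can be simulated with $O(t\log t)$ ordinary queries and any small constant error [CGM+09].

Finding the marks among the at most $cm$ matrices in the description takes $O(\sqrt{cmk})$ further queries. After that we know $X$, and hence $x$. For small $c$, this forces $Q\delta/\alpha=\tilde\Omega(\sqrt{mk})$. Since $k=\Theta(\gamma^2)$ and $\delta=4/\gamma$, the theorem follows. ∎

## Appendix A: Deferred proof from Section 3

We prove Proposition 1. Write $z=(\rho,y)$, and define
$$g(z)=\big(-B_0-\mathcal B(y),\ (\operatorname{tr}(B_j\rho))_{j\in[m]}\big),$$
$$V_z(z')=\operatorname{tr}\rho'(\log\rho'-\log\rho)+\sum_j\Big(y'_j\log\frac{y'_j}{y_j}-y'_j+y_j\Big).$$
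A *comparator* is a point $z$ with $\|y\|_1\le1$. By bilinearity,
$$T\,\mathrm{Gap}(\bar\rho,\bar y)=\max_z\sum_{t=1}^T\langle g(z_t),z-z_t\rangle,$$
where the maximum is over comparators. Each comparator satisfies $V_{z_0}(z)\le\Theta:=1+\log(mn)$.

The matrix part of $V$ is at least $\frac12\|\rho-\rho'\|_1^2$, by Pinsker's inequality. The vector part is at least $H^2(y,y')$, because $\log x\ge2(1-x^{-1/2})$. For vectors of mass at most 120, Cauchy–Schwarz gives $\|y-y'\|_1^2\le480H^2(y,y')$.

**The discount factors.** Let $\omega=1-1/L$, so that $\sum_u\kappa_ux^u=(1-x)^{-\omega}$. Write
$$(1-x)^\omega=1-\sum_{u\ge1}\mu_ux^u.$$
Then $\mu_1=\omega$, $\mu_u=\mu_{u-1}(u-1-\omega)/u$ and $\sum_u\mu_u=1$. For $u\ge2$, induction gives $\mu_u\ge\omega(1-\omega)/(u(u-1))$. Hence $\mu_u\ge1/(2Lu^2)$ for all $u\ge1$.

The sum $\sum_{t=1}^T\sum_{u\ge t}\mu_u$ is the coefficient of $x^{T-1}$ in $(1-x)^{\omega-2}$. It therefore equals
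$$\prod_{u=1}^{T-1}\Big(1+\frac1{Lu}\Big)\le e^{(1+\ln T)/L}\le4.$$

**Regret bound.** Let
$$\tilde g_t=\big(-B_0-\mathcal B(\tilde y_t),\ (\operatorname{tr}(B_j(2\rho_{t-1}-\rho_{t-2})))_j\big).$$
Inverting the convolution in steps 2 and 3 gives, for some scalar $\vartheta'_t$,
$$\eta\tilde g_t=\sum_{u\ge1}\mu_u(\log z_t-\log z_{t-u})+(\vartheta'_tI,\ \vartheta_t\mathbf 1).\tag{4}$$

Take the inner product with $z-z_t$. The last term contributes $\vartheta_t(\|y\|_1-\|y_t\|_1)$, which is nonpositive by the condition in step 3. For the other terms we use the three-point identity
$$\langle\log z_t-\log z_{t-u},z-z_t\rangle=V_{z_{t-u}}(z)-V_{z_t}(z)-V_{z_{t-u}}(z_t).$$

Now sum over $t$. For $t'\ge1$, the term $V_{z_{t'}}(z)$ appears with positive weight at most 1 and negative weight 1. The term $V_{z_0}(z)$ has total weight at most 4. Thus
$$\eta\sum_t\langle\tilde g_t,z-z_t\rangle\le4\Theta-\sum_{t=1}^T\sum_{u\ge1}\frac{V_{z_{t-u}}(z_t)}{2Lu^2}.$$

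For each block $I$, define
$$D_I=|I|^{-2}\sum_{t'\in I^-}\sum_{t\in I}V_{z_{t'}}(z_t),\qquad S=\sum_ID_I.$$
A pair of times at distance $u$ occurs in at most one block of each size, and only in blocks larger than $u/2$. Its total weight in $S$ is therefore at most $16/(3u^2)$, and so
$$\sum_t\langle\tilde g_t,z-z_t\rangle\le\frac{4\Theta}\eta-\frac S{11L\eta}.\tag{5}$$

**Distances between reference points.** The vector part of $V_z(z')$ is convex in $\log y$. Hence the average of $H^2(y_I,y_t)$ over $t\in I$ is at most $D_I$. For a block other than the root, apply the triangle inequality for $H$ through $y_t$ and average over $t\in I$. This gives
$$H^2(y_I,y_{I^\uparrow})\le2D_I+4D_{I^\uparrow}.$$
The root contributes $H^2(y_0,0)=1$. We also have $H^2(y_t,y_{t-1})\le D_{\{t\}}$.

Number all the estimators $v_a$ in the order they are drawn. Let $I_a$ be the block of $v_a$, where the block of $v'_t$ is $\{t\}$. Put $\Gamma_a=|I_a|\,\mathcal B(v_a-\mathbb Ev_a)$, with the expectation taken conditionally on the past. Definition 1 and $\sum_a|I_a|=(L+2)T$ give
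$$\sum_a\mathbb E\|\Gamma_a\|^2\le L+3+11\,\mathbb ES.\tag{6}$$

With $\delta_t=g(z_t)-g(z_{t-1})$, the error in $\tilde g_t$ splits into a prediction error and a sampling error:
$$g(z_t)-\tilde g_t=(\delta_t-\delta_{t-1})+\Big(\sum_{a:\,t\in I_a}\Gamma_a/|I_a|,\ 0\Big).$$

**Prediction error.** Let $\|z\|^2=\|\rho\|_1^2+\|y\|_1^2$. Since $\|B_j\|\le1$, we have $|\langle\delta_t,z'\rangle|\le\|z_t-z_{t-1}\|\,\|z'\|$ for every $z'$. Summation by parts and $\delta_0=0$ give
$$\sum_t\langle\delta_t-\delta_{t-1},z-z_t\rangle=\langle\delta_T,z-z_T\rangle+\sum_{t<T}\langle\delta_t,z_{t+1}-z_t\rangle\le O(1)+480S.\tag{7}$$

**Sampling error.** Let $\rho_a^-$ and $\rho_a^+$ be the averages of $\rho_t$ over $I_a^-$ and $I_a$, respectively. The sampling error contributes
$$\sum_a\operatorname{tr}\Gamma_a(\rho-\rho_a^+)\le\Big\|\sum_a\Gamma_a\Big\|-\sum_a\operatorname{tr}(\Gamma_a\rho_a^-)+\sum_a\|\Gamma_a\|\,\|\rho_a^--\rho_a^+\|_1.$$
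The right side does not depend on the comparator. We bound its three terms in expectation.

- By (2) and (6), the first term has mean $O(\sqrt{\Theta(L+\mathbb ES)})$.
- The second term has mean zero, because $\rho_a^-$ is determined before $v_a$ is drawn.
- By convexity and Pinsker's inequality, $\|\rho_a^--\rho_a^+\|_1^2\le2D_{I_a}$. Each block has at most two estimators, so the third term is at most $\frac12\sum_a\|\Gamma_a\|^2+2S$.

**Conclusion.** Combining these bounds with (5), (6) and (7) gives, for an absolute constant $c_1$,
$$T\,\mathbb E\,\mathrm{Gap}(\bar\rho,\bar y)\le\frac{4\Theta}\eta-\frac{\mathbb ES}{11L\eta}+c_1(\Theta+L+\mathbb ES).$$
For $\eta=c/L$ with $c\le1/(11c_1)$, the terms in $\mathbb ES$ have nonpositive sum. The right side is then $O(L\Theta)$, as claimed. ∎
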